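\documentclass[10pt,leqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Mod}{\mathrm{Mod}}
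\newcommand{\Spt}{\mathrm{Spt}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{The $T(2)$-local sphere and the image of J}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We express the $T(2)$-local sphere as a fiber product of the $K(2)$-local sphere with the localized topological cyclic homology of a quotient of $\THH(j_\zeta)$, where $j_\zeta$ is the $(-1)$-connective image of J spectrum. On the way we show that the height $2$ telescope conjecture becomes true after adjoining the higher $p$-power roots of unity. As an application, we determine the groups $v_2^{-1}\pi_*V(1)$ for $p\ge7$: of the $2p^2-2$ groups in one period, $5p-5$ are infinite, two have order $p$, and the rest vanish.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

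\subsection{Background and main result}

Fix an odd prime $p$. The $v_n$-periodic families in the stable homotopy groups of spheres are recorded by the $T(n)$-local sphere $\Sph_{T(n)}$. At height $1$, Miller \cite{Mil} proved that
\[
  v_1^{-1}\pi_*(\Sph/p)\cong\F_p[v_1^{\pm1}]\otimes\Lambda(\alpha_1),
\]
so that $\Sph_{T(1)}$ is the $K(1)$-local sphere $J$. At height $2$, the $K(2)$-local sphere is again computable, and Ravenel \cite{Rav84} conjectured that it agrees with $\Sph_{T(2)}$. Attempts to compute the latter by localized spectral sequences \cite{Rav92,MRS} suggested otherwise, and Burklund--Hahn--Levy--Schlank \cite{BHLS} disproved the conjecture by showing that $L_{T(2)}\K(J)$ is not $K(2)$-local. Their theorem tells us that the two spheres differ. It does not tell us what $\Sph_{T(2)}$ is.

One height lower, the local sphere is closely tied to the trace invariants of a ring of height $0$. With $j:=\tau_{\ge0}J$, Devalapurkar--Raksit \cite{DR} prove that $\TP(\Z)\simeq j^{tS^1}$ after $p$-completion, and use this to exhibit $J$ as a canonical summand of $L_{K(1)}\TC(\Z)$, refining work of B\"okstedt--Madsen \cite{BM}. There the sphere is the known object and $\TC$ the unknown one. In this paper we establish a relation of this kind between heights $1$ and $2$, where it can be read in the other direction.

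\begin{notation}\label{n:intro}
Let $\ell$ be the connective, $p$-complete Adams summand, with $\Z$ acting through the Adams operation $\Psi^{1+p}$. Set $j_\zeta:=\ell^{h\Z}$; its underlying spectrum is $\tau_{\ge-1}J$.

The ring $\pi_0\THH(j_\zeta)$ contains an idempotent for each clopen subset of $\Z_p$ \cite{LL,BHLS}. We may therefore restrict $\THH(j_\zeta)$ to any closed subset of $\Z_p$. The restriction to $\{0\}$ is $\THH(\ell)^{h\Z}$. The restriction to
\[
  P:=\{0\}\cup\{1,p,p^2,\dots\}\subseteq\Z_p
\]
is also a cyclotomic $\mathbb{E}_\infty$-ring (Construction~\ref{c:theta}).
\end{notation}

\begin{theorem}\label{t:main}
There is a cartesian square of $\mathbb{E}_\infty$-rings
\[
\begin{tikzcd}
  \Sph_{T(2)} \ar[r]\ar[d] & L_{T(2)}\TC(\THH(j_\zeta)|_P) \ar[d]\\
  \Sph_{K(2)} \ar[r] & L_{T(2)}\TC(\ell)^{h\Z},
\end{tikzcd}
\]
in which the right vertical map is restriction from $P$ to $\{0\}$.
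\end{theorem}

Half of the proof is a statement of independent interest. Carmeli--Schlank--Yanovski \cite{CSY2} construct a $\Z_p^\times$-pro-Galois extension $\Sph_{T(n)}[\omega_{p^\infty}]$ of $\Sph_{T(n)}$. Localization with respect to it, called cyclotomic completion, lies between $T(n)$- and $K(n)$-localization (see \cite[Question 7.36]{BCSY}). What \cite{BHLS} shows is that it differs from the former when $n\ge2$. At height $2$ it agrees with the latter.

\begin{theorem}\label{t:cyc}
The spectrum $\Sph_{T(2)}[\omega_{p^\infty}]$ is $K(2)$-local. Consequently, for every spectrum $X$,
\[
  L_{K(2)}X\simeq L_{T(2)}\big(X\otimes\Sph_{T(2)}[\omega_{p^\infty}]\big)^{h(\F_p^\times\times\Z)}.
\]
\end{theorem}

\subsection{Application: the $v_2$-periodic homotopy groups of $V(1)$}

For $p\ge5$, the Smith--Toda complex $V(1)=\Sph/(p,v_1)$ has a self-map $v_2$ of degree $2p^2-2$, with telescope $V(1)\otimes\Sph_{T(2)}$. The right hand column in Theorem~\ref{t:main} is accessible to the usual methods for $\TC$, and in \S\ref{s:calc} we use them to prove the following.

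\begin{theorem}\label{t:groups}
Assume that $p\ge7$, and let $0\le d<2p^2-2$. Then
\[
  \pi_d(v_2^{-1}V(1))\cong
  \begin{cases}
    \bigoplus_{\mathbb{N}}\F_p & \text{if } d<2p \text{ or } d\equiv-1,-2,-3 \pmod{2p},\\
    \F_p & \text{if } d=2p^2-5 \text{ or } d=2p^2-6,\\
    0 & \text{otherwise.}
  \end{cases}
\]
\end{theorem}

\begin{remark}
To our knowledge, the homotopy groups of a nonzero telescope of height at least $2$ have not been determined before. In \cite[\S1]{BHLS} it is announced, as joint work with Carmeli and Yanovski, that every such telescope has some homotopy group that is not finitely generated. Theorem~\ref{t:groups} is additive; we do not determine the ring structure. The bound $p\ge7$ is imposed so that $V(2)$ is a ring spectrum.
\end{remark}

Theorem~\ref{t:main} also gives a height $2$ counterpart of the fact that $\TC(\Z)$ detects the image of J.

\begin{corollary}\label{c:detect}
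For $p\ge5$, the unit map $\pi_d(v_2^{-1}V(1))\to\pi_d(v_2^{-1}V(1)\otimes\K(J))$ has finite kernel for every $d$.
\end{corollary}

\subsection{The method and its sources}

We measure the failure of descent along a $\Z_p$-tower by a spectrum that we call its defect (\S\ref{s:towers}). The constant tower on $\Sph_{T(2)}$ has nonzero defect. The main step (\S\ref{s:circle}) identifies it with a piece of the $\TC$ of $j$-valued cochains on the circle. Twisting this identification by the cyclotomic tower changes the trivial action on $j$ into the Adams action on $\ell$ (\S\ref{s:main}).

Our debt to \cite{BHLS} is large. The decomposition of $\THH(\Sph^{B\Z})$ over $\Z_p$ comes from there and from Lee--Levy \cite{LL}, and the use of cyclotomic redshift \cite{BMCSY} to compare the two heights is also that of \cite{BHLS}. The degrees of the infinite families in Theorem~\ref{t:groups} are already visible in their calculation of $V(1)_*\TC(\ell^{hp^k\Z})$ for $k\gg0$, which builds on Ausoni--Rognes \cite{AR}. What is new is that the part of $\TC(j_\zeta)$ supported on one orbit of Frobenius is exactly the difference between the two spheres. In \S\ref{ss:S-to-j} we need a substitute, in one special case at height $2$, for the description in \cite{DR} of relative $K(1)$-local K-theory by homotopy $S^1$-orbits.

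\subsection{Conventions}\label{ss:conv}

\begin{enumerate}
\item We write $L:=L_{T(2)}$ and $\one:=\Sph_{T(2)}$. Tensor products and colimits of $T(2)$-local spectra are formed in $\Spt_{T(2)}$. In this $\infty$-category the norm map of a finite group action is an equivalence \cite{Kuh}.
\item As in \cite{DR}, a cyclotomic spectrum is a Borel $S^1$-spectrum $X$ with an equivariant map $\varphi:X\to X^{tC_p}$. All cyclotomic spectra, and all constructions on them, are implicitly $p$-completed. For $X$ bounded below, $\TC(X)=\fib(\varphi-\can:X^{hS^1}\to X^{tS^1})$ \cite{NS}. The functor $\TC$ lowers connectivity by at most one and preserves colimits of uniformly bounded below diagrams \cite[\S2]{CMM}.
\item For an $S^1$-spectrum $X$, we write $\sigma$ for the Connes operator and $[p]^*X$ for the restriction of $X$ along the $p$-th power map of $S^1$.
\item For a profinite set $O$, we write $C(O)$ for the ring of continuous functions $O\to\F_p$. Exterior algebras over $\F_p$ are written $\Lambda(-)$.
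\end{enumerate}

\section{Towers}\label{s:towers}

We define the defect of a tower in \S\ref{ss:defect}, and give a criterion for it to vanish in \S\ref{ss:criterion}.

\subsection{The defect}\label{ss:defect}

\begin{definition}
For $k\ge0$, let $G_k:=\Z/p^k$. A \emph{tower} is a presheaf $M$ on the category formed by the $\Z$-sets $G_k$. It consists of objects $M_k$ with $G_k$-action and equivariant maps $M_k\to M_{k+1}$. Colimits and tensor products of towers are formed termwise, and any object is regarded as a constant tower. The colimit $M_\infty:=\colim_kM_k$ carries a $\Z$-action.
\end{definition}

\begin{example}\label{e:towers}
A spectrum $A$ with $\Z$-action gives a tower $A^{hp^\bullet\Z}$. If the action is trivial, this is the tower $A^{\T_\bullet}$ of cochains on the circles $\T_k:=\mathbb{R}/p^k\Z$.

The \emph{cyclotomic tower} is $R_k:=\one[\omega_{p^{k+1}}]^{h\F_p^\times}$, with $1\in\Z$ acting as $1+p$. Here $R_k$ is a $G_k$-Galois extension of $R_0=\one$ \cite{CSY2}.
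\end{example}

\begin{construction}\label{c:defect}
For a tower $M$ in $\Spt_{T(2)}$, set
\[
  \Gamma(M):=\colim_kM_k^{hG_k},\qquad \partial(M):=\fib\big(\Gamma(M)\to M_\infty^{h\Z}\big).
\]
We call $\partial(M)$ the \emph{defect} of $M$. For example, $\partial(R)=\fib(\one\to R_\infty^{h\Z})$.

Let $D_k:=\fib(\Sph\to\Sph^{\T_k})$. Since $(M_k^{\T_k})^{hG_k}\simeq M_k^{h\Z}$, we have $\partial(M)\simeq\Gamma(M\otimes D)$.
\end{construction}

\begin{fact}[{\cite[\S7]{BCSY}}]\label{f:affine}
For a finite $p$-group $G$, the functor $(-)^{hG}$ is a symmetric monoidal equivalence from $\Spt_{T(2)}^{BG}$ to the $\infty$-category of $T(2)$-local $\one^{BG}$-modules.
\end{fact}

\begin{lemma}\label{l:defect}
\leavevmode
\begin{enumerate}
\item The functors $\Gamma$ and $\partial$ preserve colimits.
\item If $\partial(M)=0$, then $\partial(M\otimes M')=0$ for every tower $M'$.
\item For any $A\in\Spt_{T(2)}^{B\Z}$, we have $\partial(A^{hp^\bullet\Z})=0$.
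\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) holds because $G_k$-fixed points agree with $G_k$-orbits. Fact~\ref{f:affine} gives $\Gamma(M\otimes M')\simeq\Gamma(M)\otimes_{\Gamma(\one)}\Gamma(M')$, and (2) follows on replacing $M$ by $M\otimes D$. The maps $\T_{k+1}\to\T_k$ have degree $p$, so $\colim_k\one^{\T_k}\simeq\one$. This proves (3) for $A=\one$. In general $A^{hp^\bullet\Z}$ is a module over $\one^{\T_\bullet}$, hence a retract of its tensor product with $\one^{\T_\bullet}$, and we apply (2).
\end{proof}

\subsection{A vanishing criterion}\label{ss:criterion}

\begin{proposition}\label{p:criterion}
Let $M$ be a uniformly bounded below tower of spectra. Suppose that, for each $k\ge1$, the Tate construction of $M_k$ for the subgroup of order $p$ in $G_k$ vanishes. Then $\partial(LM)=0$.
\end{proposition}

\begin{proof}
That subgroup acts freely on $\T_k$ and trivially on $\T_{k-1}$, so its Tate construction also vanishes on $M_k\otimes D_k$ and on $M_k\otimes D_{k-1}$. By \cite[Lemma II.4.1]{NS}, so does the Tate construction for $G_k$. On these spectra, therefore, $G_k$-fixed points agree with $G_k$-orbits. It follows that the spectra $Z_k:=(M_k\otimes D_k)^{hG_k}$ are uniformly bounded below, and that $\partial(LM)\simeq L(\colim_kZ_k)$.

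The transition map factors as
\[
  Z_{k-1}\to(M_k\otimes D_{k-1})_{hG_k}\to(M_k\otimes D_k)_{hG_k}\simeq Z_k.
\]
The map $D_{k-1}\to D_k$ is a map of degree $p$ between $(-2)$-spheres. After tensoring with $\F_p$ it is equivariantly null, since its source and target are then concentrated in a single degree. So $\colim_kZ_k$ is bounded below with trivial $\F_p$-homology, and its $p$-completion vanishes.
\end{proof}

\section{Cochains on the circle}\label{s:circle}

The aim of this section is Theorem~\ref{t:constant}, which expresses $\partial(\one)$ through the $\TC$ of a ring of height $1$. After preliminaries in \S\ref{ss:W}, we prove the analogous statement over the sphere spectrum in \S\ref{ss:segal}, and pass from $\Sph$ to $j$ in \S\ref{ss:S-to-j}.

\subsection{Restriction to closed subsets}\label{ss:W}

\begin{notation}\label{n:W}
Let $W_k:=\THH(\Sph^{\T_k})$. We recall its description from \cite[\S3]{BHLS} and \cite{LL}. The homology $H_*(W_k;\F_p)$ is the continuous cohomology of the free loop space $B(p^k\Z_p)\times p^k\Z_p$ of $B(p^k\Z_p)$, naturally in both circles. Thus
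\[
  H_*(W_k;\F_p)\cong C(p^k\Z_p)\otimes\Lambda(\zeta),
\]
where $\zeta$ comes from a generator of $\pi_{-1}(\Sph^{\T_k})$ and $\sigma\zeta$ is the function $a\mapsto a/p^k$. The ring $\pi_0W_k$ is that of continuous functions $p^k\Z_p\to\Z_p$.

A clopen subset $O\subseteq\Z_p$ therefore gives an idempotent $1_O\in\pi_0W_k$, which lifts uniquely to $\pi_0(W_k^{hS^1})$. For an $S^1$-equivariant $W_k$-module $X$ and a closed subset $O\subseteq\Z_p$, let $X|_O$ be obtained by inverting the idempotents of all clopen neighborhoods of $O$. It depends only on $O\cap p^k\Z_p$.
\end{notation}

\begin{lemma}[{cf.\ \cite[\S3]{BHLS}}]\label{l:W}
Let $O\subseteq p^k\Z_p$ be closed, and let $c:W_k\to[p]^*W_k$ be induced by the $p$-th power map of $S^1$.
\begin{enumerate}
\item As a $p$-complete $\Sph^{\T_k}$-module, $W_k|_O$ is free on any basis of $C(O)$ consisting of idempotents.
\item If $O\subseteq p^k\Z_p^\times$, then $W_k|_O$ is a sum of copies of $\Sigma^{-1}\Sph[S^1]$, indexed by such a basis.
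\item The map $c$ induces an equivalence $W_k|_{pO}\simeq[p]^*(W_k|_O)$.
\item The map $c^{tC_p}$ is an equivalence, and $c^{tC_p}\circ\varphi$ is, $G_k$-equivariantly, the canonical map $W_k\to W_k^{BC_p}\to([p]^*W_k)^{tC_p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1)--(3) can be checked on homology. In (2) we use the maps given by the classes $e\zeta$, for $e$ in the basis, and the fact that $\sigma\zeta$ is a unit on $O$. Statements (2) and (3) show that $c^{tC_p}$ is an equivalence.

The two maps compared in (4) are $S^1$-equivariant $\mathbb{E}_\infty$-maps, so they are determined by their restrictions to $\Sph^{\T_k}$. By \cite[Corollary IV.2.3]{NS}, these restrictions come from the Tate-valued Frobenius of $\Sph^{\T_k}$ and from its canonical map to $(\Sph^{\T_k})^{tC_p}$. These agree on $\Sph^X$ naturally in the finite space $X$, since they agree on $\Sph$ and $(-)^{tC_p}$ preserves finite limits.
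\end{proof}

\begin{construction}\label{c:theta}
For a closed subset $U\subseteq\Z_p^\times$, put $P_U:=\{0\}\cup\bigcup_{i\ge0}p^iU$, so that $P=P_{\{1\}}$. Let $A$ be $\Sph$ or $j$ with the trivial $\Z$-action, or $\ell$ with its Adams action.

By Lemma~\ref{l:W}, $\varphi(1_O)=\can(1_{pO})$ for clopen $O\subseteq p^k\Z_p$, and $\can(1_{p^k\Z_p^\times})=0$. Hence the Frobenius of $\THH(A^{hp^k\Z})$ descends uniquely to its restriction to $P_U$. We obtain a tower of $(-1)$-connective cyclotomic $\mathbb{E}_\infty$-rings, and we set
\[
  \Theta(A,U)_k:=L\,\TC\big(\THH(A^{hp^k\Z})|_{P_U}\big).
\]

The map $\THH(A^{hp^k\Z})|_{\{0\}}\to\THH(A)^{hp^k\Z}$ is an equivalence. For trivial actions this is Lemma~\ref{l:W}(1), and for $\ell$ see \cite{LL} or \cite[\S4]{BHLS}. Moreover $\colim_kA^{hp^k\Z}\to A$ is a $p$-adic equivalence. Thus
\[
  \Theta(A,\emptyset)\simeq L\TC(A)^{hp^\bullet\Z},\qquad\Theta(A,U)_\infty\simeq L\TC(A).
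\]
In particular $\partial\Theta(A,\emptyset)=0$, by Lemma~\ref{l:defect}.
\end{construction}

\begin{remark}\label{r:local}
The functor $U\mapsto\Theta(A,U)$ carries finite disjoint unions to fiber products over $\Theta(A,\emptyset)$, and decreasing intersections to colimits. Let $F$ be any functor from closed subsets of $\Z_p^\times$ to $\Spt_{T(2)}$ with these two properties. If $F(\emptyset)$ and $F(\Z_p^\times)$ vanish, then $F$ vanishes identically. Indeed, $F(U)$ is a retract of $F(\Z_p^\times)$ for $U$ clopen, and every closed set is a decreasing intersection of clopen ones.
\end{remark}

\begin{remark}\label{r:lift}
Let $X=W_k|_{P_U}$. Lemma~\ref{l:W} identifies the Frobenius of $X$ with the canonical map to the Tate construction for the trivial action. It is an equivalence by the Segal conjecture for $C_p$, because a completed sum of spheres of dimensions $0$ and $-1$ is a retract of a product of such spheres. It also has a lift
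\[
  \psi:X\to X^{BC_p}\simeq(X|_{p^{k+1}\Z_p})^{hC_p}\to X^{hC_p},
\]
the last map being the inclusion of a summand. This lift is $G_k$-equivariant and natural in $U$. It is not compatible with the maps $W_k\to W_{k+1}$, and we use it for one $k$ at a time.
\end{remark}

\begin{fact}[{\cite{BHM}; \cite[Proposition IV.3.4 and its proof]{NS}}]\label{f:bhm}
Let $X$ be a bounded below cyclotomic spectrum with an equivariant lift $\psi:X\to X^{hC_p}$ of its Frobenius. There is a natural cartesian square
\[
\begin{tikzcd}
  \TC(X)\ar[r]\ar[d] & \Sigma X_{hS^1}\ar[d,"\mathrm{Nm}"]\\
  X^{hS^1}\ar[r,"1-\psi"] & X^{hS^1},
\end{tikzcd}
\]
and the map $X^{hS^1}\to X$ identifies its horizontal fibers with $\fib(1-\psi:X\to X)$.
\end{fact}

\subsection{A Segal conjecture for $\TC$}\label{ss:segal}

The next statement is where it matters that $P\setminus\{0\}$ is a single orbit of multiplication by $p$.

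\begin{proposition}\label{p:segal}
Let $k\ge1$, and let $H\subseteq G_k$ be the subgroup of order $p$. Then the unit map $\Sph_p\to\TC(W_k|_P)^{tH}$ is an equivalence.
\end{proposition}

\begin{proof}
Put $X:=W_{k-1}|_P$ and $X':=W_k|_P$. Let $X_0$ be the factor of $X$ supported at the point $p^{k-1}$, so that $X_0\simeq\Sigma^{-1}\Sph[S^1]$. By Lemma~\ref{l:W}(1), $X'$ is $H$-equivariantly a sum of copies of $\Sph^{\T_k}$. Hence, in $S^1$-spectra, the norm $X'_{hH}\to X'^{hH}$ is an equivalence, and $X\to X'^{hH}$ is the projection away from $X_0$.

We claim that in \emph{cyclotomic} spectra, the $H$-fixed points of $X'$ are all of $X$. For a cyclotomic spectrum $T$, the spectrum of cyclotomic maps from $T$ to $X$ is the fiber of
\[
  \varphi_*-\tau:\operatorname{map}^{S^1}(T,X)\to\operatorname{map}^{S^1}(T,X^{tC_p}),\qquad\tau(f)=f^{tC_p}\circ\varphi_T.
\]
Compare this map with the $H$-fixed points of the corresponding map for $X'$. On the source, the comparison is split surjective with fiber $\operatorname{map}^{S^1}(T,X_0)$. The Frobenius maps of $X$ and $X'$ are equivalences (Remark~\ref{r:lift}), so the comparison is also split surjective on the target, and $\varphi_*$ induces an equivalence between the two fibers. On the other hand, $\tau$ induces the zero map between them, because $X_0^{tC_p}=0$. This proves the claim.

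We thus have a norm map $X'_{hH}\to X$ of cyclotomic spectra. By the first paragraph, the underlying $S^1$-spectrum of its cofiber is $X_0$. The functor $\TC$ preserves the limit and the colimit involved, so it carries this map to the norm map of $\TC(X')$. Since $X_0^{tS^1}=0$, we get
\[
  \TC(X')^{tH}\simeq X_0^{hS^1}\simeq\Sph_p.
\]
Finally, a ring with additive group $\Z_p$ is generated over $\Z_p$ by its unit.
\end{proof}

\begin{corollary}\label{c:sphere}
The unit map induces an equivalence $\partial(\one)\simeq\partial\Theta(\Sph,\{1\})$.
\end{corollary}

\begin{proof}
As $\Sph_p^{tH}\simeq\Sph_p$, Proposition~\ref{p:criterion} applies to the cofiber of $\Sph_p\to\TC(W_\bullet|_P)$.
\end{proof}

\subsection{From the sphere to the image of J}\label{ss:S-to-j}

\begin{fact}\label{f:K}
We use the following results on algebraic K-theory.
\begin{enumerate}
\item (Purity \cite{LMMT,CMNN}.) The functor $L\K$ inverts $(T(1)\oplus T(2))$-equivalences of $\mathbb{E}_1$-rings.
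\item (Descent \cite[Corollary 4.16]{CMNN}.) If $A\to A'$ is a $K(1)$-local Galois extension for a finite $p$-group $G$, then $L\K(A)\simeq L\K(A')^{hG}$.
\item For a connective $\mathbb{E}_1$-ring $A$ with $\Z$-action, the trace $L\K(A^{h\Z})\to L\TC(A^{h\Z})$ is an equivalence. Indeed, by \cite[Theorem B]{Lev} the fiber of $\K\to\TC$ has the same value on $A^{h\Z}$ as on $(\pi_0A)^{h\Z}$. This value is a $\K(\Z)$-module, hence $T(2)$-acyclic by (1).
\end{enumerate}
\end{fact}

\begin{notation}\label{n:Q}
Let $Q$ be the fiber of the augmentation $\THH(\Sph[B^2C_p])\to\THH(\Sph)$. Recall that $\THH(\Sph[B^2C_p])\simeq\Sph[\mathcal{L}B^3C_p]$, where $\mathcal{L}$ denotes the free loop space. The equivalence $\mathcal{L}X\simeq(\mathcal{L}X)^{hC_p}$ gives it, and hence $Q$, a Frobenius lift $\psi$ \cite[\S IV.3]{NS}.

Recall also that $B^3C_p$ is $T(2)$-acyclic \cite{CSY1}, and that there is an $\F_p^\times$-equivariant decomposition
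\[
  \one[B^2C_p]\simeq\one\times\one[\omega_p].
\]
The first projection is the augmentation, and the second factor is a faithful $\F_p^\times$-Galois extension of $\one$ \cite{CSY2}.
\end{notation}

\begin{lemma}\label{l:retract}
The fiber of the map of towers $\Theta(\Sph,\Z_p^\times)\to\Theta(j,\Z_p^\times)$ is a retract of $L\TC(W_\bullet\otimes Q)$.
\end{lemma}

\begin{proof}
For an $\mathbb{E}_1$-ring $A$, write $\Mod_A$ for the $\infty$-category of $T(2)$-local $A$-modules, and put $\mathcal{K}(A):=L\K(\Mod_A^\omega)$. The $\infty$-category $\Mod_A^\omega$ is the kernel of $\mathrm{Perf}(L_2^fA)\to\mathrm{Perf}(L_1^fA)$ (see \cite[\S2]{BMCSY}). So localization and purity give a natural fiber sequence
\[
  \mathcal{K}(A)\to L\K(A)\to L\K(L_1^fA).
\]
Since $j$ is $T(2)$-acyclic and $\Sph\to j$ is a $T(1)$-equivalence, purity identifies the last term with $L\K(A\otimes j)$. By Fact~\ref{f:K}(3), the fiber in the statement is then $\mathcal{K}(\Sph^{\T_\bullet})$.

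Let $\Delta:=\F_p^\times$ and $G:=B^2C_p\rtimes\Delta$. By Notation~\ref{n:Q} and Galois descent,
\[
  \Mod_{A[G]}\simeq(\Mod_A\times\Mod_{A[\omega_p]})^{h\Delta}\simeq\Mod_{A[\Delta]}\times\Mod_A.
\]
The map $A[G]\to A[\Delta]$ is an $L_1^f$-equivalence. Hence, naturally in $A$,
\[
  \mathcal{K}(A)\simeq\fib\big(\mathcal{K}(A[G])\to\mathcal{K}(A[\Delta])\big)\simeq\fib\big(L\K(A[G])\to L\K(A[\Delta])\big).
\]
For $A=\Sph^{\T_k}$, Fact~\ref{f:K}(3) rewrites this as $L\TC(W_k\otimes Q')$, where $Q':=\fib(\Sph[\mathcal{L}BG]\to\Sph[\mathcal{L}B\Delta])$. The fiber of $\mathcal{L}BG\to\mathcal{L}B\Delta$ over $g\in\Delta$ is contractible for $g\ne1$, and is $\mathcal{L}B^3C_p$ for $g=1$. So the cyclotomic map $Q_{h\Delta}\to Q'$ is an equivalence. As $|\Delta|$ is prime to $p$, this makes $Q'$ a retract of $Q$.
\end{proof}

\begin{lemma}\label{l:null}
The map $Q\to(LQ)^{hC_p}$ induced by $\psi$ is $S^1$-equivariantly null.
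\end{lemma}

\begin{proof}
Let $B:=\one[\mathcal{L}B^3C_p]$. The inclusion of the based loops gives an equivalence $\one[B^2C_p]\simeq B$. So the augmentation $B\to\one$ is the quotient by an idempotent $e$, and $LQ\simeq eB$. The lift $\psi$ induces an equivariant $\mathbb{E}_\infty$-map $B\to B^{hC_p}$. Its composite with $B^{hC_p}\to B$ is induced by multiplication by $p$ on $B^2C_p$, which is null, so this composite kills $e$. An idempotent of $B^{hC_p}$ is determined by its image in $B$. Hence $B\to B^{hC_p}$ kills $e$, and factors equivariantly through the augmentation. Since $LQ$ is an equivariant retract of $B$, the claim follows.
\end{proof}

\begin{lemma}\label{l:ghost}
The tower $L\TC(W_\bullet\otimes Q)$ has zero defect.
\end{lemma}

\begin{proof}
The tower $L\TC(W_\bullet|_{\{0\}}\otimes Q)\simeq L\TC(Q)^{\T_\bullet}$ has zero defect by Lemma~\ref{l:defect}. So it suffices to treat $E_k:=L\TC(X_k)$, where
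\[
  X_k:=\fib(W_k\to W_k|_{\{0\}})\otimes Q\simeq\bigoplus_{i\ge0}X_{k,i},\qquad X_{k,i}:=W_k|_{p^i\Z_p^\times}\otimes Q.
\]
Note that $X_{k,i}=0$ for $k>i$. Put $E_{k,i}:=(LX_{k,i})^{hS^1}$. The projections define a map of towers
\[
  g:E_\bullet\to\prod_iE_{\bullet,i}.
\]

Fix $k$. By Remark~\ref{r:lift} and Notation~\ref{n:Q}, $X_k$ has a $G_k$-equivariant Frobenius lift. By Lemma~\ref{l:null}, the induced map $X_k\to(LX_k)^{hC_p}$ is $(S^1\times G_k)$-equivariantly null. Fact~\ref{f:bhm} therefore gives a $G_k$-equivariant equivalence $E_k\simeq L\Sigma(X_k)_{hS^1}$, under which the map $E_k\to(LX_k)^{hS^1}$ is the norm. By Lemma~\ref{l:W}(2,3), each $X_{k,i}$ is induced from a finite subgroup of $S^1$, so its $T(2)$-local norm map is an equivalence. Thus $g_k$ is $G_k$-equivariantly the canonical map $\bigoplus_iE_{k,i}\to\prod_iE_{k,i}$.

Let $F$ be a finite spectrum of type $2$. We have shown that $g$ maps $F_*(E_k^{hG_k})$ isomorphically onto the subgroup $\bigoplus_iF_*(E_{k,i}^{hG_k})$ of the product. Since $g$ is a map of towers, these isomorphisms are compatible as $k$ varies. Each summand vanishes for large $k$, so $\Gamma(E)=0$. The same argument without fixed points gives $E_\infty=0$.
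\end{proof}

\begin{theorem}\label{t:constant}
The unit map induces an equivalence $\partial(\one)\simeq\partial\Theta(j,\{1\})$. In particular, $\partial(\one)$ admits the structure of a module over $L\TC(j)\simeq L\K(J)$.
\end{theorem}

\begin{proof}
The fiber of $\partial\Theta(\Sph,U)\to\partial\Theta(j,U)$ vanishes for $U=\emptyset$, and for $U=\Z_p^\times$ by Lemmas~\ref{l:retract} and~\ref{l:ghost}. By Remark~\ref{r:local} it vanishes for $U=\{1\}$. Now apply Corollary~\ref{c:sphere}.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

In \S\ref{ss:twist} we prove Theorem~\ref{t:main} with $R_\infty^{h\Z}$ in place of $\Sph_{K(2)}$. In \S\ref{ss:K2} we prove Theorem~\ref{t:cyc}, which identifies these two rings. Both steps rest on Theorem~\ref{t:constant}.

\subsection{Twisting by the cyclotomic tower}\label{ss:twist}

\begin{notation}\label{n:redshift}
Let $J_k:=L_{K(1)}(\ell^{hp^k\Z})$. This is the height $1$ analogue of the tower $R$. By Fact~\ref{f:K},
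\[
  \Theta(\ell,\Z_p^\times)\simeq L\K(J_\bullet),\qquad\Theta(j,\Z_p^\times)\simeq L\K(J^{\T_\bullet}).
\]
Cyclotomic redshift \cite[Theorem 4.11 and \S1.4]{BMCSY} gives, on taking $\F_p^\times$-fixed points, an equivalence of towers of $\mathbb{E}_\infty$-rings
\[
  L\K(J)\otimes R\simeq L\K(J_\bullet).
\]
We write $\iota:R\to\Theta(\ell,U)$ for the resulting ring maps. The equivariant $\mathbb{E}_\infty$-map $j\to\ell$ induces $\Theta(j,U)\to\Theta(\ell,U)$, and multiplying this with $\iota$ gives
\[
  m_U:\Theta(j,U)\otimes R\to\Theta(\ell,U).
\]
\end{notation}

\begin{proposition}\label{p:twist}
For every closed subset $U\subseteq\Z_p^\times$, the map $\partial(m_U)$ is an equivalence.
\end{proposition}

\begin{proof}
For $U=\emptyset$ both defects vanish, by Lemma~\ref{l:defect}. By Remark~\ref{r:local}, we may assume that $U=\Z_p^\times$. Let $A_k:=J^{\T_k}\otimes_JJ_k$. Then $m_U$ factors as
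\[
  L\K(J^{\T_\bullet})\otimes R\to L\K(A_\bullet)\to L\K(J_\bullet),
\]
where the second map is induced by multiplication.

The first map is an equivalence. To see this, fix $k$ and let $G_k$ act on the second tensor factor only. By descent, both sides then have fixed points $L\K(J^{\T_k})$, and taking fixed points is conservative by Fact~\ref{f:affine}.

The second map has a section, induced by the unit $J_\bullet\to A_\bullet$. It suffices to show that this section is an equivalence on $(-)_\infty$ and on $\Gamma$. For the former, note that $\colim J_k\to\colim A_k$ is a $p$-adic equivalence, and apply purity. For the latter, Galois descent along $J\to J_k$ shows that $A_k$, with its diagonal action, is a $G_k$-Galois extension of $A_k^{hG_k}\simeq J_k^{h\Z}$. So descent gives $\Gamma(L\K(J_\bullet))\simeq L\K(J)$ and
\[
  \Gamma(L\K(A_\bullet))\simeq\colim_kL\K(J_k^{h\Z})\simeq L\K\big((\colim_kJ_k)^{h\Z}\big).
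\]
The $p$-completion of $\colim J_k$ is the periodic Adams summand. Hence $J\to(\colim J_k)^{h\Z}$ is a $p$-adic equivalence, and purity finishes the proof.
\end{proof}

\begin{corollary}\label{c:square}
The map $\iota$ induces a cartesian square of $\mathbb{E}_\infty$-rings
\[
\begin{tikzcd}
  \one\ar[r]\ar[d] & L\TC(\THH(j_\zeta)|_P)\ar[d]\\
  R_\infty^{h\Z}\ar[r] & L\TC(\ell)^{h\Z}.
\end{tikzcd}
\]
\end{corollary}

\begin{proof}
The map $\Theta(\ell,U)_0\to\Gamma\Theta(\ell,U)$ is an equivalence for $U=\emptyset$, and by descent for $U=\Z_p^\times$. By Remark~\ref{r:local} it is one for $U=\{1\}$. We obtain the square by evaluating the transformation $\Gamma\to(-)_\infty^{h\Z}$ on $\iota:R\to\Theta(\ell,\{1\})$. On vertical fibers it gives the composite
\[
  \partial(R)\to\partial(\Theta(j,\{1\})\otimes R)\to\partial\Theta(\ell,\{1\}).
\]
The first map is an equivalence by Theorem~\ref{t:constant} and Lemma~\ref{l:defect}(2), and the second by Proposition~\ref{p:twist}.
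\end{proof}

\subsection{The cyclotomic extension is $K(2)$-local}\label{ss:K2}

The next lemma plays Segal's splitting against a Thom spectrum. We believe that this idea goes back to Hopkins's study of the Bousfield class of $\mathbb{CP}^\infty$ \cite{Hop}, and we claim no originality for it.

\begin{lemma}\label{l:HP}
Let $Y$ be a $p$-local spectrum with $Y\otimes\Sigma^\infty\mathbb{HP}^\infty=0$ and $Y\otimes\mathrm{BP}=0$. Then $Y=0$.
\end{lemma}

\begin{proof}
By the Snaith splitting, the space $\Omega^\infty\Sigma^\infty\mathbb{HP}^\infty$ is $Y$-acyclic. So is its retract $\mathrm{BSp}\simeq\Omega^\infty\Sigma^4\mathrm{ko}$ \cite{Seg,Bec}. The bar construction preserves acyclicity, so $G:=\Omega\mathrm{BO}\langle8\rangle\simeq\Omega^\infty\Sigma^7\mathrm{ko}$ is $Y$-acyclic. The Thom spectrum $\mathrm{MO}\langle8\rangle$ is the homotopy orbit spectrum for an action of $G$ on $\Sph$. Its bar resolution shows that $Y\simeq Y\otimes\mathrm{MO}\langle8\rangle$.

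At odd primes, the tensor product of $\mathrm{MO}\langle8\rangle$ with a suitable finite spectrum of type $0$ is a sum of shifts of $\mathrm{BP}$ \cite{HR}. By the thick subcategory theorem, $Y\otimes\mathrm{MO}\langle8\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cyc}]
Let $R':=\one[\omega_{p^\infty}]$, and let $X$ be the fiber of $R'\to L_{K(2)}R'$. It is a $K(2)$-acyclic $R'$-module, and we must show that it vanishes.

By Theorem~\ref{t:constant}, $X\otimes\partial(\one)$ is a module over $R_\infty\otimes L\K(J)\simeq L\TC(\ell)$. This ring is $K(2)$-local, by Hahn--Raksit--Wilson \cite[Theorem 6.6.4]{HRW}. As $L_2$ is smashing, its $T(2)$-local modules are $K(2)$-local too. So $X\otimes\partial(\one)=0$, which means that
\[
  \colim_kX^{BG_k}\to X^{B\Z}
\]
is an equivalence. This map commutes with the involutions given by inversion in $G_k$ and in $\Z$. The $(+1)$-eigenspace of the target is just the summand $X$.

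The chromatic Fourier transform \cite[Theorem A]{BCSY} gives equivalences $R'^{BG}\simeq R'[BG^\vee]$, natural in the finite abelian $p$-group $G$, where $G^\vee$ is the Pontryagin dual. So the source is $X[B(\mathbb{Q}_p/\Z_p)]\simeq X[\mathbb{CP}^\infty]$, with the involution given by complex conjugation. Its $(+1)$-eigenspace is $X[\mathbb{HP}^\infty]$. We conclude that $Y:=T(2)\otimes X$ satisfies $Y\otimes\Sigma^\infty\mathbb{HP}^\infty=0$. Also $Y\otimes\mathrm{BP}=0$, because $T(2)\otimes\mathrm{BP}$ has the Bousfield class of $K(2)$ \cite[\S1]{Hov}. By Lemma~\ref{l:HP} we have $Y=0$, and so $X=0$.

For the second assertion, the right hand side is now known to be $K(2)$-local. The natural map to it is a $K(2)$-equivalence, because $K(2)$-local spectra are cyclotomically complete \cite[\S7.3]{BCSY}.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Theorem~\ref{t:cyc} gives $R_\infty^{h\Z}\simeq\Sph_{K(2)}$. Substitute this in Corollary~\ref{c:square}.
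\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:detect}]
Both lower corners of the square in Theorem~\ref{t:main} have degreewise finite $V(1)$-homotopy, by \cite[Theorem 6.3.22]{Rav86} and \cite[Theorem 0.3]{AR}. Hence so does the fiber of the upper horizontal map. That map factors through $L\TC(j_\zeta)\simeq L\K(J)$.
\end{proof}

\section{The $v_2$-periodic homotopy groups of $V(1)$}\label{s:calc}

Throughout this section $p\ge7$. We describe the stalks of $\THH(j_\zeta)$ in \S\ref{ss:stalks}, prove a vanishing statement in \S\ref{ss:upper} and an infinitude statement in \S\ref{ss:lower}, and deduce Theorem~\ref{t:groups} in \S\ref{ss:final}.

\subsection{The stalks of $\THH(j_\zeta)$}\label{ss:stalks}

\begin{notation}\label{n:N}
Let $\nu:=2p^2-2$ and $V:=V(2)$. As in \cite[\S7]{BHLS}, we use that $V$ is a homotopy commutative and associative ring spectrum. Put
\[
  Y:=\THH(j_\zeta),\qquad Y_i:=Y|_{\{p^i\}},\qquad N:=\TC\big(\fib(Y|_P\to Y|_{\{0\}})\big).
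\]
The spectrum $N$ is $(-2)$-connective, and Theorem~\ref{t:main} gives a fiber sequence
\[
  v_2^{-1}V(1)\otimes N\to v_2^{-1}V(1)\to L_{K(2)}V(1).
\]
Let $I\subseteq\Z/\nu$ be the set of residues in the first case of Theorem~\ref{t:groups}. It is the image of the set of integers
\[
  \widetilde I:=[-1,2p-1]\ \cup\ \{2ip-e: 1\le i\le p,\ 1\le e\le3\}\ \cup\ [2p^2-3,\,2p^2+2p-4].
\]
\end{notation}

\begin{fact}[Lee--Levy \cite{LL}]\label{f:LL}
There is an isomorphism of rings
\[
  V(1)_*Y\cong C(\Z_p)\otimes\Lambda(\zeta,\lambda_1,\lambda_2)\otimes\F_p[\mu],\qquad|\lambda_i|=2p^i-1,\quad|\mu|=2p^2,
\]
in which $C(\Z_p)\otimes\Lambda(\zeta)$ comes from $W_0$. The map $\varphi:V(1)_*Y\to V(1)_*Y^{tC_p}$ is an isomorphism in large degrees.
\end{fact}

\begin{lemma}\label{l:sigma}
We have $V_*Y\cong C(\Z_p)\otimes\Lambda(\zeta,\lambda_1,\lambda_2,\epsilon)\otimes\F_p[\mu]$, with $|\epsilon|=2p^2-1$. The class $\sigma\zeta$ is the function $a\mapsto a$, and the other generators can be chosen so that $\sigma\epsilon=\mu$ and $\sigma\lambda_1=\sigma\lambda_2=\sigma\mu=0$.
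\end{lemma}

\begin{proof}
The class $v_2$ vanishes in $V(1)_*j_\zeta=\Lambda(\zeta)$. This gives $\epsilon\in V_*j_\zeta$ and the description of the ring. The classes $\sigma\lambda_1$ and $\sigma\mu$ lie in zero groups, while $\sigma\epsilon$ and $\sigma\lambda_2$ lie in $C(\Z_p)\mu$.

Map to $H_*(\THH(\F_p)\otimes W_0;\F_p)$, using $V\to\F_p$ and $j_\zeta\to\F_p^{\T_0}$. Modulo $\zeta$ and decomposables, $\epsilon$ goes to a unit multiple of the Milnor generator $\tau_2$. By B\"okstedt's calculation \cite{Bok}, $\sigma\tau_2$ is nonzero modulo the augmentation ideal of the dual Steenrod algebra. So $\sigma\epsilon$ is nonzero at every point of $\Z_p$. We may now rescale $\mu$, and modify $\lambda_2$ by a multiple of $\epsilon$.
\end{proof}

In the homotopy fixed point and Tate spectral sequences we have $d^2=t\sigma$, where $|t|=-2$. For a closed subset $O\subseteq p\Z_p$, the pages following $d^2$ for $V\otimes(Y|_O)^{hS^1}$ and $V\otimes(Y|_O)^{tS^1}$ are thus
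\begin{equation}\label{e:E4}\tag{$*$}
  C(O)\otimes\Lambda(\zeta,\lambda_1,\lambda_2)\otimes\F_p[t,\mu]/(t\mu)
  \quad\text{and}\quad
  C(O)\otimes\Lambda(\zeta,\lambda_1,\lambda_2)\otimes\F_p[t^{\pm1}].
\end{equation}
For $(-)^{tC_p}$ one adjoins an exterior class of degree $-1$ to the second of these. For $O\subseteq\Z_p^\times$ the class $\sigma\zeta$ is a unit, so after $d^2$ the Tate spectral sequences vanish and the fixed point spectral sequence lies in filtration zero.

\begin{lemma}\label{l:sheaf}
Let $F$ be one of $(-)^{hS^1}$, $(-)^{tS^1}$, $(-)^{tC_p}$, and let $V'$ be a finite extension of shifts of $V$. For each $d$ there is a locally constant sheaf of finite abelian groups on $\Z_p$ whose group of sections over any closed subset $O$ is $V'_dF(Y|_O)$.
\end{lemma}

\begin{proof}
Such sheaves are closed under kernels, cokernels and extensions, and taking sections over $O$ is exact. So we may assume that $V'=V$. Each term of the spectral sequence is then of the asserted form. After $d^2$ there are finitely many nonzero terms in each total degree, so the same is true of the abutment.
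\end{proof}

In particular, $V'\otimes N$ is the fiber of
\begin{equation}\label{e:N}\tag{$**$}
  \varphi-\can:\bigoplus_{i\ge0}V'\otimes Y_i^{hS^1}\to\bigoplus_{i\ge1}V'\otimes Y_i^{tS^1},
\end{equation}
where $\can$ preserves the index $i$ and $\varphi$ raises it by one.

\begin{lemma}\label{l:frob}
Let $i\ge0$.
\begin{enumerate}
\item The Frobenius induces an isomorphism $V_*Y_i[\mu^{-1}]\cong V_*Y_{i+1}^{tC_p}$.
\item The groups $V_*Y_{i+1}^{tS^1}$ lie in degrees congruent to $-2,-1,0,2p-3,2p-2,2p-1$ modulo $2p^2$.
\item The kernel of $\varphi:V_*Y_i^{hS^1}\to V_*Y_{i+1}^{tS^1}$ lies in positive filtration. The fiber of $\varphi:V\otimes Y_i^{hS^1}\to V\otimes Y_{i+1}^{tS^1}$ has no homotopy above degree $2p^2+2p-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:E4}, the $S^1$-Tate spectral sequence for $Y$ has differentials on only finitely many pages. So some $t^{p^r}$ survives, and $V_*Y^{tC_p}$ contains a unit of nonzero degree. By Fact~\ref{f:LL}, multiplication by $\varphi(\mu)$ on $V_*Y^{tC_p}$ is bijective in large degrees, hence in all degrees. So $V_*Y[\mu^{-1}]\cong V_*Y^{tC_p}$, and (1) follows by taking stalks.

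In $V_*Y_i[\mu^{-1}]$ the class $\sigma\epsilon$ is a unit, so this ring is $\ker(\sigma)\otimes\Lambda(\epsilon)$. As $Y_{i+1}^{tS^1}\simeq(Y_{i+1}^{tC_p})^{hS^1}$, we get $V_*Y_{i+1}^{tS^1}\cong\ker(\sigma)$. This has the graded dimension of $\Lambda(\zeta,\lambda_1,\lambda_2)\otimes\F_p[\mu^{\pm1}]$, which proves (2). Statement (3) holds because $V_*Y_i\to V_*Y_i[\mu^{-1}]$ is injective, and the top class $\mu^{-1}\lambda_1\lambda_2\epsilon$ of its cokernel has degree $2p^2+2p-3$.
\end{proof}

\subsection{Vanishing}\label{ss:upper}

\begin{lemma}\label{l:diff}
Let $i\ge1$. In the Tate spectral sequence for $V\otimes Y_i^{tS^1}$, the first differential after $d^2$ is $d^{2p}$. Up to a unit, $d^{2p}(t)=t^{p+1}\lambda_1$, and $d^{2p}$ vanishes on $\zeta$, $\lambda_1$ and $\lambda_2$.
\end{lemma}

\begin{proof}
Only differentials $d^r$ with $r$ even can occur, and they raise the internal degree by $r-1$. Inspecting \eqref{e:E4}, we find that the first possible one is $d^{2p}$, and that
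\[
  d^{2p}t=c\,t^{p+1}\lambda_1,\qquad d^{2p}\zeta=a\,t^p\lambda_1\zeta,\qquad d^{2p}\lambda_1=0,\qquad d^{2p}\lambda_2=b\,t^p\lambda_1\lambda_2
\]
for some $a,b,c\in\F_p$. Write $W:=W_0|_{\{p^i\}}$, which is $\Sph^{S^1/C_{p^i}}$ by Lemma~\ref{l:W}.

To see that $c\ne0$, map $Y_i$ to $\THH(\Z)\otimes W$. In the mod $p$ Tate spectral sequence for $\THH(\Z)$, the class $d^{2p}(t)$ is a unit multiple of $t^{p+1}\lambda_1$ \cite[\S5]{BM}. We have $\sigma\zeta=0$ in $V_*W$, and $V_*\THH(\Z)$ vanishes in degrees strictly between $0$ and $2p-1$. So $t^{p+1}\lambda_1$ is still nonzero on the $E^{2p}$-page for $V\otimes\THH(\Z)\otimes W$. Hence $c\ne0$, and we rescale $\lambda_1$ so that $c=1$.

The class $\zeta$ comes from $W$, whose fixed point spectral sequence computes the $V$-cohomology of $BC_{p^i}$ by skeleta. There $\zeta$ is a class in $H^1(BC_{p^i};\F_p)$. In degrees at most $2p$, the groups $\pi_*V$ are spanned by $1$ and $\alpha_1$. So the only possible differential on $\zeta$ of length at most $2p$ is given by the Steenrod operation $\mathcal{P}^1$, which vanishes on $H^1$. Hence $a=0$.

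Lift $b$ to an integer and put $\lambda':=t^{-b}\lambda_2$. This is a $d^{2p}$-cycle, and the next page is $\F_p[t^{\pm p}]\otimes\Lambda(\zeta,\lambda_1,\lambda')$. For reasons of internal degree, the multiples of $\lambda'$ are infinite cycles. The remaining classes of even degree lie in degrees $0$ and $-2$ modulo $2p$. The classes $t^{pm}\lambda'$ fill the residue class $2b-1$ modulo $2p$, and the classes $t^{pm}\zeta\lambda_1\lambda'$ fill the residue class $2b-3$. By Lemma~\ref{l:frob}(2) the abutment fills no residue class modulo $2p$, so each of these two families contains a boundary. Thus $2b$ and $2b-2$ both lie in $\{0,-2\}$ modulo $2p$, which forces $b=0$ in $\F_p$.
\end{proof}

\begin{proposition}\label{p:upper}
We have $V_dN=0$ unless $d\in\widetilde I\cup\{-2\}$.
\end{proposition}

\begin{proof}
By \eqref{e:N}, the spectrum $V\otimes N$ has an exhaustive increasing filtration whose graded pieces are the fibers of the maps $\varphi:V\otimes Y_i^{hS^1}\to V\otimes Y_{i+1}^{tS^1}$. Since $N$ is $(-2)$-connective, it suffices to show that the homotopy of each such fiber in degrees at least $-1$ lies in $\widetilde I$.

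By Lemma~\ref{l:frob}, the cokernel of $\varphi$ contributes only in degrees at most $2p^2+2p-4$ that are congruent to $-3,-2,-1,2p-4,2p-3,2p-2$ modulo $2p^2$. Those that are at least $-1$ lie in $\widetilde I$.

The kernel of $\varphi$ lies in positive filtration, so it is zero for $i=0$. For $i\ge1$, the fixed point page in \eqref{e:E4} injects into the Tate page in positive filtration. By Lemma~\ref{l:diff}, the kernel is therefore detected in the span of
\[
  t^{pm}\cdot\Lambda(\zeta,\lambda_1,\lambda_2)\quad(m\ge1),\qquad t^e\lambda_1\cdot\Lambda(\zeta,\lambda_2)\quad(0<e<p).
\]
A class of the first kind that has degree at least $-1$ has degree at most $2p^2-2$ and congruent to $-1$, $-2$ or $-3$ modulo $2p$. A class of the second kind has degree in $[0,2p-3]$ or in $[2p^2-1,2p^2+2p-4]$. All these degrees lie in $\widetilde I$.
\end{proof}

\begin{lemma}\label{l:bottom}
The group $\pi_{-2}(N)/p$ is generated by the image of $\zeta$ under the composite
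\[
  \pi_{-1}(\Sph^{B\Z})\to\pi_{-1}(\TC(\ell)^{h\Z})\to\pi_{-2}(N)
\]
of the unit map and the boundary map.
\end{lemma}

\begin{proof}
Let $X:=\fib(W_0|_P\to W_0|_{\{0\}})$. By Fact~\ref{f:LL}, the map $X\to\fib(Y|_P\to Y|_{\{0\}})$ has connective cofiber. So $\pi_{-2}\TC(X)\to\pi_{-2}N$ is surjective, and we may replace $Y$ by $W_0$.

The spectra $X$, $W_0|_P$ and $W_0|_{\{0\}}$ are $(-1)$-connective and have compatible Frobenius lifts. For each of them, Fact~\ref{f:bhm} shows that $\fib(1-\psi)\to\TC$ is bijective on $\pi_{-2}$ and surjective on $\pi_{-1}$. Now $\pi_{-1}(X)/p$ has basis $1_{\{p^i\}}\zeta$ for $i\ge0$, and $\psi$ raises $i$ by one. So $\pi_{-2}(\TC(X))/p$ is generated by the class of $1_{\{1\}}\zeta$. In $W_0|_P$ we have $(1-\psi)\zeta=1_{\{1\}}\zeta$, so up to sign this class is the boundary of $\zeta$.
\end{proof}

\subsection{Infinitude}\label{ss:lower}

For large $i$ the stalk $Y_i$ resembles $Y|_{\{0\}}=\THH(\ell)^{h\Z}$. We exploit this by means of a variable $z$ that keeps track of $i$.

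\begin{construction}
For a bounded below cyclotomic spectrum $X$, let $\TC_z(X)$ be the fiber of
\[
  z\varphi-\can:X^{hS^1}\otimes\Sph[z]\to X^{tS^1}\otimes\Sph[z].
\]
Let $\rho_*(X)$ be the localization of the $\Z[z]$-module $\pi_*\TC_z(X)$ at the prime ideal $(p)$. The functor $\rho_*$ carries cofiber sequences to long exact sequences. Put $V^{(m)}:=V(1)/v_2^m$.
\end{construction}

\begin{lemma}\label{l:spread}
If $\rho_d(V^{(m)}\otimes\THH(\ell)^{h\Z})\ne0$, then $V^{(m)}_dN$ is infinite.
\end{lemma}

\begin{proof}
Fix a degree $e$. Let $\mathcal{A}$ and $\mathcal{B}$ be the sheaves of Lemma~\ref{l:sheaf} for $V^{(m)}_e(-)^{hS^1}$ and $V^{(m)}_e(-)^{tS^1}$, with stalks $A$ and $B$ at $0$. Then $\can$ is a map $\mathcal{A}\to\mathcal{B}$, and $\varphi$ is a map from $\mathcal{A}$ to the pullback of $\mathcal{B}$ along multiplication by $p$. The sheaves and both maps are constant near $0$. After discarding finitely many finite summands, the map \eqref{e:N} on $\pi_e$ therefore becomes $z\varphi-\can:A[z]\to B[z]$.

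Taking $e=d$ and $e=d+1$, we see that $V^{(m)}_dN$ is finite if and only if $\pi_d\TC_z(V^{(m)}\otimes\THH(\ell)^{h\Z})$ is finite. A finite $\Z[z]$-module is killed by a monic polynomial, so its localization at $(p)$ vanishes.
\end{proof}

\begin{fact}[{\cite{AR}; see \cite[\S6]{HRW} and \cite[\S7]{BHLS}}]\label{f:AR}
Let $\Xi$ be the graded vector space with basis
\[
  t^e\lambda_1,\qquad t^{pe}\lambda_2,\qquad t^{pe}\lambda_1\lambda_2,\qquad t^e\lambda_1\lambda_2\qquad(0<e<p).
\]
Naming classes by their representatives in the fixed point and Tate spectral sequences, we have
\begin{align*}
  V_*\TC^-(\ell)&\cong\big(\F_p[t^{p^2},\mu]/(t^{p^2}\mu)\otimes\Lambda(\lambda_1,\lambda_2)\big)\oplus\Xi,\\
  V_*\TP(\ell)&\cong\F_p[t^{\pm p^2}]\otimes\Lambda(\lambda_1,\lambda_2).
\end{align*}
The subspace $t^{mp^2}\Lambda(\lambda_1,\lambda_2)$ lies in the image of $\can$ for $m\ge0$, and in the image of $\varphi$ for $m\le0$. The class $\lambda_2$ comes from $\pi_*\TC(\ell)$.
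\end{fact}

\begin{lemma}\label{l:generic}
Let $d_0$ be the degree of a basis element of $\Xi$, and let $0\le r<m$. Then $\rho_*(V^{(m)}\otimes\THH(\ell)^{h\Z})$ is nonzero in degrees $d_0+r\nu$ and $d_0+r\nu-1$.
\end{lemma}

\begin{proof}
In each degree, $V_*\TP(\ell)$ has dimension at most one and is hit by $\can$ or by $\varphi$. So $z\varphi-\can$ is surjective over $\F_p(z)$, and its kernel $\rho_*(V\otimes\THH(\ell))$ has the graded dimension of $\Xi$. The class $t^e\lambda_1$ lies in this kernel, because $V_*\TP(\ell)$ vanishes in its degree. The products of these classes with $\lambda_2$ span the kernel in degrees above $\nu$.

Consider the cofiber sequence $\Sigma^\nu V^{(m-1)}\to V^{(m)}\to V$ and its boundary map
\[
  \rho_d(V\otimes\THH(\ell))\to\rho_{d-\nu-1}(V^{(m-1)}\otimes\THH(\ell)).
\]
By induction on $m$, the groups $\rho_*(V^{(m-1)}\otimes\THH(\ell))$ lie in positive degrees. So the boundary map vanishes for $d\le\nu$. It commutes with multiplication by $\lambda_2$, so it vanishes for all $d$. Hence $\rho_{d_0+r\nu}(V^{(m)}\otimes\THH(\ell))$ is a nonzero module of finite length.

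The $\Z$-action on $\ell$ is locally unipotent modulo $p$, and hence so is the action on $\THH(\ell)$ \cite[Appendix A]{BHLS}. By the spectral sequences, $\Psi^{1+p}-1$ is then nilpotent on each of the finite groups in Fact~\ref{f:AR}, and so on the module just considered. Its kernel and cokernel there are both nonzero, which gives the claim.
\end{proof}

\begin{proposition}\label{p:lower}
If the residue of $d$ lies in $I$, then $\pi_d(v_2^{-1}V(1)\otimes N)$ is infinite.
\end{proposition}

\begin{proof}
Modulo $\nu$, the degrees $d_0$ of the four families in $\Xi$ are, respectively,
\[
  1,3,\dots,2p-3;\qquad 2ip-1\ \ (1\le i<p);\qquad 2ip-2\ \ (2\le i\le p);\qquad 2,4,\dots,2p-2.
\]
So $I$ is exactly the set of residues of the numbers $d_0$ and $d_0-1$. By Proposition~\ref{p:upper}, the groups $V_*N$ are bounded above, so $V(1)_dN\cong\pi_d(v_2^{-1}V(1)\otimes N)$ for large $d$. Fix such a $d$ with residue in $I$. Since $N$ is bounded below, $V(1)_dN\cong V^{(m)}_dN$ for large $m$. This group is infinite by Lemmas~\ref{l:spread} and~\ref{l:generic}.
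\end{proof}

\subsection{The proof}\label{ss:final}

\begin{proof}[Proof of Theorem~\ref{t:groups}]
By Ravenel's calculation \cite[Theorem 6.3.22]{Rav86}, $\pi_*L_{K(2)}V(1)$ is free of rank $12$ over $\F_p[v_2^{\pm1}]$. Six generators lie in degrees
\[
  0,\qquad 2p-3,\qquad 2p-4,\qquad 2p^2-2p-1,\qquad 2p^2-2p-2,\qquad -3,
\]
and the other six lie one degree lower. All twelve degrees have residue in $I$, except for $-3$ and $-4$.

Write $F_d:=\pi_d(v_2^{-1}V(1)\otimes N)$, and consider the exact sequence
\[
  \pi_{d+1}L_{K(2)}V(1)\to F_d\to\pi_d(v_2^{-1}V(1))\to\pi_dL_{K(2)}V(1)\to F_{d-1}
\]
of Notation~\ref{n:N}. The middle term is a countable $\F_p$-vector space. For $d\in I$ it is infinite, by Proposition~\ref{p:lower}.

By Proposition~\ref{p:upper}, the map $v_2:V(1)_{d-\nu}N\to V(1)_dN$ is surjective unless $d\in\widetilde I\cup\{-2\}$. As $N$ is bounded below, it follows that $F_d=0$ unless the residue of $d$ lies in $I\cup\{-2\}$. In particular $F_{-3}=F_{-4}=F_{-5}=0$. So the middle term is $\F_p$ for $d\equiv-3,-4$, and it is zero for residues outside $I\cup\{-2,-3,-4\}$.

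It remains to treat $d=-2$. No element of $\widetilde I$ is congruent to $-2$, so $F_{-2}$ is a quotient of $V(1)_{-2}N=\pi_{-2}(N)/p$. By Lemma~\ref{l:bottom} it is generated by the boundary of $\zeta$. The unit map $\Sph^{B\Z}\to L\TC(\ell)^{h\Z}$ factors through $R_\infty^{h\Z}\simeq\Sph_{K(2)}$, so $\pi_{-1}L_{K(2)}V(1)\to F_{-2}$ is surjective. Since $\pi_{-2}L_{K(2)}V(1)=0$, we conclude that $\pi_{-2}(v_2^{-1}V(1))=0$.
\end{proof}

\end{document}
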